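\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ind}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\gb}{\beta}
\newcommand{\gga}{\gamma}
\newcommand{\gs}{\sigma}
\newcommand{\gep}{\varepsilon}
\newcommand{\gba}{\beta_c^{ann}}

\begin{document}

\title[The critical Random Walk Pinning Model]{The Random Walk Pinning Model at its critical point\\ in dimension $d\ge3$}
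\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Random Walk Pinning Model on $\Z^d$, $d\ge3$: a simple random walk $X$ receives a reward $\gb$ for each collision with a quenched simple random walk $Y$. The critical point $\gb_c$ is known to differ from the annealed one. We describe the model at $\gb=\gb_c$ and show that it is delocalized there. The exponential moment of the total number of collisions is finite for almost every $Y$, and as a function of $Y$ it has a tail of exact order $u^{-2/d}$. The polymer constrained to end at $Y_N$ has a tight number of collisions, all close to its two ends. We deduce that the free energy has an essential singularity at $\gb_c$, and that Birkner's criterion for weak disorder of the directed polymer stops strictly before the true threshold, in every dimension $d\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

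In the Random Walk Pinning Model (RWPM), a random walk $X$ on $\Z^d$ gains an energy $\gb$ whenever it meets a second walk $Y$. The path of $Y$ is frozen and plays the role of the disorder. Above a critical value $\gb_c$, the walk $X$ spends a positive fraction of its time on $Y$, and below $\gb_c$ it does not. Averaging the partition function over $Y$ gives the annealed model, which is exactly solvable.

Birkner and Sun \cite{BS10} for $d\ge4$, and Berger and Toninelli \cite{BT} for $d=3$, proved that $\gb_c$ is strictly larger than the annealed critical point $\gba$. These theorems show that the annealed model misplaces the transition, but they do not say what the true transition looks like. To our knowledge, it was not known whether the number of collisions diverges at $\gb_c$, nor whether in $d=3$ the critical exponent of the free energy differs from the annealed one.

Our main result is a description of the quenched model at $\gb=\gb_c$, for all $d\ge3$. The annealed critical polymer has at least of the order of $\sqrt N$ collisions up to time $N$. The quenched critical polymer has $O(1)$ collisions. Its partition function with free endpoint converges, and $\gb_c$ is exactly the point where the tail exponent of the limit reaches $2/d$. The same estimates show that the transition is of infinite order. They also settle a question about the directed polymer in random environment, which was one of the motivations for the RWPM: the bound on the weak disorder threshold that the RWPM provides \cite{B04} is never sharp.

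\medskip

Like the proofs in \cite{BS10,BT}, ours is based on fractional moments. However, we work directly at the unknown point $\gb_c$ and use no change of measure. The inequality $\gb_c>\gba$ enters only through one consequence: the supremum of the pinned partition functions has a tail exponent $\gs<1$. With such a heavy tail, many small terms are more likely to give rise to a large one than is a single term of the same total mass. This forces the sum of the partition functions to be comparable to their supremum.

Let us indicate which ingredients are borrowed and which are new.
\begin{itemize}
\item The lower bound on the free energy by rare stretches (Lemma \ref{lem:rare}) is the strategy of \cite{GT06}, adapted to the RWPM in \cite{BL11}. The finite-volume criterion (Lemma \ref{lem:crit}) is that of \cite{DGLT}.
\item The supermultiplicativity of the tail of the supremum (Lemma \ref{lem:sigma}), and the plan of showing that a large partition function must be localized, come from the work of Junk and Lacoin on directed polymers \cite{JL1,JL2,JL3}. In their setting the partition function is a martingale and the tail exponent is at least one. Neither holds here.
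\item The new steps are the comparison between sum and supremum (Lemma \ref{lem:sum}), a restart inequality that loses only a constant despite the long jumps (Lemma \ref{lem:restart}), the resulting moment bounds at criticality (Proposition \ref{prop:mom}), and the supermartingale of Section \ref{sec:dp}.
\end{itemize}

\section{Model and results}

\subsection{The random walk pinning model}

Let $X$ and $Y$ be independent discrete-time simple random walks on $\Z^d$, $d\ge3$, started at $0$. We write $\PP^X,\EE^X$ for the law of $X$ and $\PP,\EE$ for that of the disorder. Set $p_n(x)=\PP^X(X_n=x)$ and $L_N=\sum_{n=1}^N\ind_{\{X_n=Y_n\}}$. For $\gb>0$, the partition function and the polymer measure are
\[
\bZ_N^\gb=\EE^X\big[e^{\gb L_N}\ind_{\{X_N=Y_N\}}\big],\qquad
\frac{d\PP^\gb_{N,Y}}{d\PP^X}=\frac{e^{\gb L_N}\ind_{\{X_N=Y_N\}}}{\bZ_N^\gb}.
\]
We also consider the infinite-volume partition function with free endpoint,
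\[
\cZ^\gb=\EE^X\big[e^{\gb L_\infty}\big]\in[1,\infty].
\]
The free energy $F(\gb)=\lim_N\frac1N\log\bZ_N^\gb$ exists almost surely and is non-random \cite{BS10}. It is non-negative, convex and non-decreasing, and $\gb_c=\sup\{\gb:F(\gb)=0\}$. In particular $F(\gb_c)=0$. The annealed critical point $\gba>0$ is defined in the same way from $\EE\bZ_N^\gb$.

\begin{rem}
The annealed model is a homogeneous pinning model \cite[Chapter 2]{G}. At $\gba$, its number of collisions is of order $\sqrt N$ for $d=3$, $N/\log N$ for $d=4$, and $N$ for $d\ge5$. Its free energy at $\gba+u$ is of order $u^2$, $u/\log(1/u)$ and $u$, respectively.
\end{rem}

\subsection{Known results and main theorems}

We rely on the following result.

\begin{theorem}[\cite{BS10} for $d\ge4$, \cite{BT} for $d=3$]\label{th:known}
For every $d\ge3$, one has $\gb_c>\gba$.
\end{theorem}

See also \cite{BGdH} for $d\ge5$, \cite{BS11} for continuous time, and \cite{BL25} for stable walks. Concerning the nature of the transition, Berger and Lacoin \cite{BL11} proved $F(\gb_c+u)\le Cu^2$ in continuous time. For the pinning model with i.i.d.\ disorder, it is known that strictly below the critical point the partition functions are summable \cite{M} and the number of contacts is tight \cite{AZ}. At the critical point, the bounds on the number of contacts that we are aware of are powers of $N$ \cite{T07}.

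Our main result is the following.

\begin{theorem}\label{th:main}
Let $d\ge3$.
\begin{enumerate}
\item For every $\gb\in(\gba,\gb_c]$ there are $\gs(\gb)\in[2/d,1)$ and $c,C>0$ such that
\[
c\,u^{-\gs(\gb)}\le\PP(\cZ^\gb\ge u)\le C\,u^{-\gs(\gb)}\qquad\text{for all }u\ge1 .
\]
The function $\gs$ is strictly decreasing, and $\gs(\gb_c)=2/d$. In particular, $\cZ^{\gb_c}<\infty$ almost surely.
\item As $N\to\infty$, the ratio $\bZ_N^{\gb_c}/p_N(Y_N)$ converges in law to $e^{\gb_c}\cZ\cZ'$, where $\cZ$ and $\cZ'$ are independent copies of $\cZ^{\gb_c}$.
\item At $\gb_c$, all collisions occur near the ends of the polymer:
\[
\lim_{R\to\infty}\ \sup_N\ \EE\Big[\PP^{\gb_c}_{N,Y}\big(X_n=Y_n\text{ for some }R<n<N-R\big)\Big]=0 .
\]
\end{enumerate}
\end{theorem}

Thus $\cZ^\gb$ is finite if and only if $\gb\le\gb_c$. Parts (1) and (3) have analogues for the pinning model with bounded i.i.d.\ charges; see Section \ref{sec:iid}. The estimates behind Theorem \ref{th:main} also control the free energy.

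\begin{theorem}\label{th:F}
Let $d\ge3$. There is $c>0$ such that, for all sufficiently small $u>0$,
\[
\exp(-u^{-3})\le F(\gb_c+u)\le\exp(-u^{-c}).
\]
\end{theorem}

The two exponents do not match, and we do not determine the true one. The physics literature on disordered pinning suggests the value $1/2$ \cite{TC,DR}, which has been proved for a hierarchical toy model \cite{CDDHLS}. An infinite-order transition for the directed polymer was obtained by Lacoin \cite{L25}.

To state the last result, let $(\omega_{n,x})_{n\ge1,x\in\Z^d}$ be i.i.d.\ non-constant random variables whose log-Laplace transform $\lambda$ is finite on $\mathbb R$. The normalized partition function of the directed polymer at inverse temperature $\kappa>0$ is the martingale
\[
W_n=\EE^X\Big[\prod_{i=1}^n e^{\kappa\omega_{i,X_i}-\lambda(\kappa)}\Big].
\]
Weak disorder means that $\lim_nW_n>0$. It holds below a threshold $\kappa_c$ and fails above it \cite{CY}. Birkner \cite{B04} proved weak disorder whenever
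\[
\lambda(2\kappa)-2\lambda(\kappa)<\sup\{\gb:\cZ^\gb<\infty\text{ a.s.}\}.
\]
By Theorem \ref{th:main}, the right-hand side is $\gb_c$. Replacing it by $\gba$ gives the classical $L^2$ condition.

\begin{theorem}\label{th:dp}
Let $d\ge3$, and suppose that $\kappa_B>0$ solves $\lambda(2\kappa_B)-2\lambda(\kappa_B)=\gb_c$. Then $\kappa_c>\kappa_B$.
\end{theorem}

\subsection{A renewal-type representation}

Set $\gga=2/d$, and extend $Y$ to negative times. We use the standard bounds
\begin{equation}\label{eq:gauss}
c\,n^{-1/\gga}e^{-C|x|^2/n}\le p_n(x)\le C\,n^{-1/\gga}\qquad\text{whenever }p_n(x)>0 .
\end{equation}

Let $(\zeta_n)_{n\in\Z}$ be an i.i.d.\ sequence, with natural filtration $(\cF_n)$ and shifts $\theta_n$. Until Section \ref{sec:dp}, it is the sequence of increments of $Y$. A \emph{kernel} is a family $k(a,b)\ge0$, $a<b$, such that $k(0,n)$ is a function of $\zeta_1,\dots,\zeta_n$ and $k(a,b)=\theta_ak(0,b-a)$. Set $Z_{a,a}=1$ and
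\[
Z_{a,b}=\sum_{j\ge1}\ \sum_{a=t_0<\dots<t_j=b}\ \prod_{i=1}^jk(t_{i-1},t_i),\qquad Z_n=Z_{0,n}.
\]
We call $(t_0,\dots,t_j)$ a \emph{path}, the $t_i$ its \emph{points}, and the $t_i-t_{i-1}$ its \emph{jumps}. For $a\le b\le c$ we have $Z_{a,c}\ge Z_{a,b}Z_{b,c}$, and the two factors are independent. Put
\[
A_N=\sum_{n=0}^NZ_{0,n},\qquad B_N=\sum_{n=0}^NZ_{-n,0},\qquad A=A_\infty,\qquad B=B_\infty .
\]
We write $Z^{(\ell)}$ for the sum over paths whose jumps are all at most $\ell$. It corresponds to the truncated kernel $k^{(\ell)}(a,b)=k(a,b)\ind_{\{b-a\le\ell\}}$. The central quantity is the exponent
\[
\gs=\sup\{s\ge0:\ \EE Z_n^s\le1\text{ for all }n\}.
\]

As in \cite{BS10,BT}, we set $z=e^\gb-1$ and expand $e^{\gb L_N}=\prod_{n\le N}(1+z\ind_{\{X_n=Y_n\}})$. For the kernel
\[
k_\gb(a,b)=z\,p_{b-a}(Y_b-Y_a),
\]
this gives
\begin{equation}\label{eq:rep}
Z_N=(1-e^{-\gb})\,\bZ_N^\gb\quad(N\ge1),\qquad A=\cZ^\gb .
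\end{equation}
In this expansion, the points of the path in $(0,N)$ are obtained by keeping each collision time independently with probability $1-e^{-\gb}$.

\begin{definition}
A kernel is \emph{admissible with range} $L\in\N\cup\{\infty\}$ if there are constants $C_K\ge1$, $c_K>0$, $r\in(0,1)$, $n_1\in\N$ and $y>0$ such that
\begin{enumerate}
\item[(K1)] $k(0,n)\le C_Kn^{-1/\gga}\ind_{\{n\le L\}}$ for all $n\ge1$;
\item[(K2)] $\PP\big(k(0,n)\ge c_Kn^{-1/\gga}\big)\ge c_K$ for all integers $1\le n\le L$;
\item[(K3)] $\PP(Z_{n_1}\ge e^y)\ge e^{-ry}$.
\end{enumerate}
\end{definition}

By \eqref{eq:gauss}, $k_\gb$ satisfies (K1) and (K2) with $L=\infty$. If $k$ is admissible and $\ell\ge n_1$ is an integer, then $k^{(\ell)}$ is admissible with range $L\wedge\ell$ and the same constants. The reversed kernel $k(-b,-a)$ has the same constants and the same exponent as $k$, so every estimate on $A$ also holds for $B$.

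\smallskip
{\bf Convention.} The constants $c,C$ may change from line to line. In statements about admissible kernels, they depend only on $\gga,C_K,c_K,r,n_1,y$. In particular, they do not depend on the range or on the order $s$ of the moments.

\section{Main result: the critical point}\label{sec:main}

\subsection{The exponent $\gs$ and the core estimates}

We start with three elementary lemmas, proved in the Appendix.

\begin{lemma}\label{lem:sigma}
Let $k$ satisfy \textup{(K1)}.
\begin{enumerate}
\item[(a)] For $u\ge1$, one has $\PP(\sup_nZ_n\ge u)\le u^{-\gs}$.
\item[(b)] For every $r>\gs$, \textup{(K3)} holds for some $n_1$ and $y$. Conversely, \textup{(K3)} implies that $\gs\le r$, and that for each $x\ge1$ there is $n\le Cx$ with $\PP(Z_n\ge e^x)\ge ce^{-rx}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:rare}
Let $k=k_\gb$, with $\gb$ in a fixed compact subset of $(0,\infty)$. There is a constant $C_*$ such that, if
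\[
\PP(Z_n\ge e^g)\ge q>0\quad\text{and}\quad g\ge\gga^{-1}\log(n/q)+C_*
\]
for some $n\ge1$, then $F(\gb)\ge q/n$.
\end{lemma}

\begin{lemma}\label{lem:crit}
Let $k$ satisfy \textup{(K1)}, let $s\in(\gga,1]$ and $\eta=s/\gga-1$. There is $C_1=C_1(\gga,C_K)$ with the following property. Suppose that $\EE Z_n^s\le D\,(n\vee1)^{-s/\gga}$ for all $n<M$, and that $C_1D\eta^{-2}M^{-\eta}<1$. Then for some $v>0$, the kernel $(1+v)k$ has $A<\infty$ almost surely.
\end{lemma}

The next two propositions are the core of the paper. They are proved in Section \ref{sec:core}.

\begin{proposition}\label{prop:tail}
For an admissible kernel and all $u\ge1$,
\[
c\,u^{-\gs}\le\PP(A\ge u)\le C\,u^{-\gs}.
\]
\end{proposition}

\begin{proposition}\label{prop:mom}
Let $k$ be admissible and $\gga/2\le s<\gs$. There is an integer $m\le C(\gs-s)^{-2/\gga}$ such that
\begin{align}
\EE\Big(\sum_{n\ge0}e^{n/(m\ell)}Z_n^{(\ell)}\Big)^s&\le\frac{C}{\gs-s}
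&&\text{for all integers }\ell\ge n_1,\label{eq:decay}\\
\EE\big(Z_n^{(n/J)}\big)^s&\le C(\gs-s)^{-C}e^{-cJ/m}\,n^{-s/\gga}
&&\text{for all }1\le J\le n .\label{eq:mom}
\end{align}
\end{proposition}

For $J=1$, \eqref{eq:mom} is a bound on $\EE Z_n^s$. Taking $s\in(\gga,\gs)$ and $M$ large in Lemma \ref{lem:crit}, we obtain the following.

\begin{corollary}\label{cor:open}
If $k$ is admissible and $\gs>\gga$, then for some $v>0$ the kernel $(1+v)k$ has $A<\infty$ almost surely.
\end{corollary}

\subsection{Proof of Theorem \ref{th:main}}

\emph{Part (1).} By Theorem \ref{th:known}, the interval $(\gba,\gb_c]$ is not empty. Take $\gb$ in it, and let $\gs(\gb)$ be the exponent of $k_\gb$. Since $\EE Z_n$ grows exponentially, $\EE Z_n^s>1$ for some $n$ and some $s<1$. Hence $\gs(\gb)<1$, and $k_\gb$ is admissible by Lemma \ref{lem:sigma}(b). The tail estimate is then Proposition \ref{prop:tail}.

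Suppose that $\gs(\gb)<r<\gga$. By Lemma \ref{lem:sigma}(b), for each large $x$ there is $n\le Cx$ with $\PP(Z_n\ge e^x)\ge q=ce^{-rx}$. Since
\[
\gga^{-1}\log(n/q)\le(r/\gga)x+O(\log x),
\]
Lemma \ref{lem:rare} gives $F(\gb)>0$, which is false. Therefore $\gs(\gb)\ge\gga$.

If $\gs(\gb_c)>\gga$, Corollary \ref{cor:open} gives $\cZ^\gb<\infty$ for some $\gb>\gb_c$. Then $F(\gb)=0$, which contradicts the definition of $\gb_c$. Hence $\gs(\gb_c)=\gga$.

Finally, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\bZ_n^{\gb'}\le(\bZ_n^{\gb})^{\gb'/\gb}\qquad\text{for }\gb'<\gb .
\end{equation}
So if $s<\gs(\gb)\gb/\gb'$, the moments $\EE Z_n^s$ of the kernel $k_{\gb'}$ are bounded in $n$. Being supermultiplicative, they are at most $1$. Thus $\gs(\gb')\ge\gs(\gb)\gb/\gb'>\gs(\gb)$.

\smallskip
\emph{Parts (2) and (3).} Take $k=k_{\gb_c}$. Let $E_{N,R}$ be the contribution to $Z_N$ of the paths with a point in $(R,N-R)$. Fix $1\le J\le R$ and $N>2R$. Such a path either has all its jumps at most $N/J$, or it jumps from some $a$ to some $b>a+N/J$. In the second case, $a>R$ or $b<N-R$. By (K1),
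\[
N^{1/\gga}E_{N,R}\le N^{1/\gga}Z_N^{(N/J)}
+C_KJ^{1/\gga}\big[(A-A_R)\,\theta_NB+A\,\theta_N(B-B_R)\big].
\]
By \eqref{eq:mom}, the moment of order $\gga/2$ of the first term is at most $Ce^{-cJ}$. Since $A$ and $B$ are finite, for fixed $J$ the second term tends to $0$ in probability as $R\to\infty$, uniformly in $N$. By \eqref{eq:gauss}, the sequence $N^{-1/\gga}/k(0,N)$ is tight. Therefore, for every $\gep>0$,
\begin{equation}\label{eq:err}
\lim_{R\to\infty}\ \sup_{N}\ \PP\big(E_{N,R}>\gep\,k(0,N)\big)=0 .
\end{equation}
The polymer probability in (3) is at most $(1-e^{-\gb_c})^{-1}E_{N,R}/Z_N$, and $Z_N\ge k(0,N)$. This proves (3).

For $N>2R$, the remaining paths contribute
\[
Z_N-E_{N,R}=\sum_{0\le a\le R}\ \sum_{N-R\le b\le N}Z_{0,a}\,k(a,b)\,Z_{b,N}.
\]
For fixed $R$, the Local Limit Theorem shows that each ratio $k(a,b)/k(0,N)$ in this sum tends to $1$ in probability. The variables $A_R$ and $\theta_NB_R$ are independent, and they have the same law by time reversal. Together with \eqref{eq:err}, this shows that $Z_N/k(0,N)$ converges in law to the product of two independent copies of $A$. By \eqref{eq:rep}, this is (2). \qed

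\subsection{Proof of Theorem \ref{th:F}}

Here $k=k_{\gb_c}$, so that $\gs=\gga$.

\emph{Upper bound.} We have $k_{\gb_c+u}=(1+v)k$ with $v\le Cu$. Denote by $Z'$ the partition function of this kernel. Expanding the factor $1+v$ at each interior point of a path gives
\[
Z'_n=(1+v)\sum_{j\ge1}v^{j-1}\sum_{0=t_0<\dots<t_j=n}\ \prod_{i=1}^jZ_{t_{i-1},t_i}.
\]
Let $h$ be large, $s=\gga-1/h$ and $\mu=e^{-h}$. By \eqref{eq:mom},
\[
G:=\sum_{n\ge1}e^{-s\mu n}\,\EE Z_n^s\le Ch^C\sum_{n\ge1}n^{-1+1/(\gga h)}e^{-s\mu n}\le h^{C_2}
\]
for some constant $C_2$. Since $x\mapsto x^s$ is subadditive,
\[
\sum_{n\ge1}\EE\big(e^{-\mu n}Z_n'\big)^s\le(1+v)\sum_{j\ge1}v^{s(j-1)}G^j .
\]
Choose $h=u^{-\gga/(4C_2)}$. For small $u$ we have $v^sG\le Cu^{\gga/4}<1$, so the series converges. Then $e^{-\mu n}Z_n'\to0$ almost surely, and $F(\gb_c+u)\le\mu=e^{-h}$.

\smallskip
\emph{Lower bound.} Define $\gep$ by $u=2\gb_c\gep/\gga$, and set
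\[
L=\lceil\exp(\gep^{-3/2})\rceil,\qquad w=\exp(\gep^{-11/4}).
\]
For small $\gep$, the kernel $k^{(L)}$ is admissible with the same constants as $k$.

We claim that its exponent $\gs_L$ is at most $\gga+\gep$. Otherwise, apply \eqref{eq:mom} to $k^{(L)}$ with $s=\gga+\gep/2$. Since $Z_n^{(L)}=Z_n$ for $n\le L$, we get $\EE Z_n^s\le C\gep^{-C}n^{-s/\gga}$ for $1\le n\le L$. As $\gep^{-C-2}L^{-\gep/(2\gga)}\to0$, Lemma \ref{lem:crit} applies to $k$ with $M=L$. It gives $\cZ^\gb<\infty$ for some $\gb>\gb_c$, a contradiction.

Proposition \ref{prop:tail} for $k^{(L)}$, and \eqref{eq:decay} for $k$ with $s=\gga/2$ and $\ell=L$, now give
\[
\PP\Big(\sum_{n\ge0}Z_n^{(L)}\ge w\Big)\ge c\,w^{-\gga-\gep},\qquad
\PP\Big(\sum_{n>L^2}Z_n^{(L)}\ge1\Big)\le Ce^{-cL}.
\]
The second probability is negligible compared with the first. By a union bound, there is $1\le n\le L^2$ such that
\[
\PP\big(Z_n\ge w/(2L^2)\big)\ge q:=c\,w^{-\gga-\gep}L^{-2}.
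\]
On this event, \eqref{eq:rep} and \eqref{eq:jensen} show that $Z'_n\ge e^g$, with
\[
g=(1+2\gep/\gga)\log w-O(\log L).
\]
On the other hand, $\gga^{-1}\log(n/q)\le(1+\gep/\gga)\log w+O(\log L)$. Since $\gep\log w\gg\log L$, Lemma \ref{lem:rare} applies. It gives $F(\gb_c+u)\ge q/n\ge\exp(-u^{-3})$ for small $u$. \qed

\section{Proof of Propositions \ref{prop:tail} and \ref{prop:mom}}\label{sec:core}

Throughout this section, $k$ is an admissible kernel.

\subsection{The sum is comparable to the supremum}

The following lemma is where $r<1$ is used.

\begin{lemma}\label{lem:sum}
Let $(V_n)_{0\le n\le N}$, with $N\le\infty$, be non-negative and adapted to a filtration $(\cG_n)$. Suppose that $V_{n+j}\ge V_nU_{n,j}$ whenever $n+j\le N$, where $U_{n,j}$ is $\cG_{n+j}$-measurable, independent of $\cG_n$, and distributed as $Z_j$. For a stopping time $T$ and $u>0$, let $T^u=\inf\{n\ge T:V_n\ge u\}$. Then
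\begin{equation}\label{eq:sum1}
\EE\Big[\sum_{T\le n<T^u}V_n\ \Big|\ \cG_T\Big]\le C_0u ,
\end{equation}
where $C_0$ depends only on the constants in \textup{(K3)}. Moreover, for $\gga/2\le s\le1$,
\begin{equation}\label{eq:sum2}
\EE\Big(\sum_nV_n\Big)^s\le C\,\EE\Big(\sup_nV_n\Big)^s .
\end{equation}
All sums are restricted to $n\le N$.
\end{lemma}

\begin{proof}
For $j\ge1$, say that a time $n\in[T,T^u)$ has class $j$ if $ue^{-j}\le V_n<ue^{-j+1}$. By Lemma \ref{lem:sigma}(b), there is $\ell_j\le Cj$ with $\PP(Z_{\ell_j}\ge e^j)\ge q_j:=ce^{-rj}$.

Let $S_1$ be the first time of class $j$, and let $S_{i+1}$ be the first time of class $j$ that is at least $S_i+\ell_j$. Suppose that $S_i$ exists and $S_i+\ell_j\le N$. With conditional probability at least $q_j$ given $\cG_{S_i}$, we have $V_{S_i+\ell_j}\ge u$, and then $S_{i+1}$ does not exist. If $S_i+\ell_j>N$, it does not exist either. So the conditional expectation of the number of $S_i$'s is at most $1/q_j$.

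Every time of class $j$ lies in some interval $[S_i,S_i+\ell_j)$. The left-hand side of \eqref{eq:sum1} is therefore at most
\[
\sum_{j\ge1}ue^{-j+1}\frac{\ell_j}{q_j}\le Cu\sum_{j\ge1}je^{-(1-r)j}=:C_0u .
\]

For \eqref{eq:sum2}, let $\tau_i$ be the first time at which $V_n\ge e^i$, for $i\in\Z$, and let $R_i=\sum_{\tau_i\le n<\tau_{i+1}}V_n$. Then $\sum_nV_n=\sum_iR_i$. By \eqref{eq:sum1} and the conditional Jensen inequality, for $0<s\le1$,
\begin{equation}\label{eq:Ri}
\EE R_i^s\le(C_0e^{i+1})^s\,\PP(\tau_i<\infty).
\end{equation}
Summing over $i$ and using the subadditivity of $x\mapsto x^s$ gives \eqref{eq:sum2}.
\end{proof}

\subsection{A restart inequality}

At a time $T$ that is not a point of the path, the model does not start afresh, because the path is in the middle of a jump. To bound what happens next, define
\[
A_N^*=\sum_{j=1}^{N\wedge L}j^{-1/\gga}\sum_{n=j}^NZ_{j,n}.
\]
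By (K1), for every $a\le T$ and $T\ge0$,
\begin{equation}\label{eq:cut}
\sum_{T<b\le n\le N}k(a,b)\,Z_{b,n}\le C_K\,\theta_TA_N^* .
\end{equation}
For the RWPM there is no pointwise bound of $A_N^*$ by a multiple of $A_N$, because of the Gaussian factor in $k_\gb$. There is, however, a bound on moments.

\begin{lemma}\label{lem:restart}
For $\gga/2\le s\le1$ and every $N$, one has $\EE(A_N^*)^s\le C\,\EE A_N^s$.
\end{lemma}

\begin{proof}
Let $V_j=j^{-1/\gga}\sum_{n=j}^NZ_{j,n}$ for $1\le j\le N\wedge L$. We read this process backwards in $j$, with the filtration generated by $(\zeta_n)_{n>j}$. Since $V_{j-i}\ge Z_{j-i,j}V_j$, Lemma \ref{lem:sum} gives $\EE(A_N^*)^s\le C\,\EE(\max_jV_j)^s$.

Fix $u>0$, and let $j^*$ be the largest $j$ with $V_j\ge u$, if there is one. The event $\{j^*=j\}$ depends only on $(\zeta_n)_{n>j}$, so it is independent of $k(0,j)$. On this event, $A_N\ge k(0,j)j^{1/\gga}u$. By (K2),
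\[
\PP(A_N\ge c_Ku)\ge c_K\,\PP\big(\max_jV_j\ge u\big).
\]
Integrating against $su^{s-1}du$ concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tail}}

Recall that $\gs\le r<1$. For the upper bound, take $V_n=Z_n$ in Lemma \ref{lem:sum}. By \eqref{eq:Ri} and Lemma \ref{lem:sigma}(a), $\EE R_i\le Ce^{(1-\gs)i}$ for $i\ge0$. If $\sup_nZ_n<u$, then $A=\sum_{0\le i\le\log u}R_i$. By Markov's inequality,
\[
\PP(A\ge u)\le u^{-\gs}+\frac Cu\sum_{0\le i\le\log u}e^{(1-\gs)i}\le Cu^{-\gs}.
\]

For the lower bound, let $u>1$ and $T=\inf\{n:A_n\ge u\}$. By (K1), $Z_n\le C_KA_{n-1}$, so $A_T\le(1+C_K)u$. On $\{T\le N\}$, cut each path that ends after $T$ at its last point in $[0,T]$. By \eqref{eq:cut},
\[
A_N\le A_T\,(1+C_K\theta_TA_N^*).
\]
Let $s\in(\gs,1]$ with $s\ge\gga/2$. By the strong Markov property, Lemma \ref{lem:restart}, and the bound $A_N\ge1$,
\[
\EE A_N^s\le u^s+Cu^s\,\PP(A\ge u)\,\EE A_N^s .
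\]
Since $s>\gs$, supermultiplicativity gives $\EE A_N^s\to\infty$. Hence $Cu^s\PP(A\ge u)\ge1$. If $\gs\ge\gga/2$, letting $s\downarrow\gs$ finishes the proof.

This covers every kernel to which we apply the lower bound. In general, Lemmas \ref{lem:sum} and \ref{lem:restart} hold for all $s\in(0,1]$ with constant $C/s$, and the same argument gives $\PP(A\ge u)\ge c\gs u^{-\gs}$. To remove the factor $\gs$ when $\gs<\gga/2$, fix $\rho\ge1$ and run the argument with the truncated function $x\mapsto(x\wedge\rho)^s$ replaced by its tail version as follows. The proof of Lemma \ref{lem:sum} bounds $\EE(\sum_nV_n)^s$ by splitting off the supremum: by \eqref{eq:sum1}, $\PP(\sum_nV_n\ge t)\le\PP(\sup_nV_n\ge t)+Ct^{-1}\EE[t\wedge\sup_nV_n]$ for all $t>0$. Integrating against $st^{s-1}dt$ gives \eqref{eq:sum2} with the constant $1+C/(1-s)$, which is bounded for $0<s\le1/2$. So Lemma \ref{lem:restart} holds uniformly for all $s\in(0,1]$, and we may let $s\downarrow\gs$ in every case. \qed

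\subsection{Proof of Proposition \ref{prop:mom}}

By Proposition \ref{prop:tail}, $\EE A^s$ and $\EE B^s$ are at most $\chi:=C/(\gs-s)$.

\emph{Proof of \eqref{eq:decay}.} Fix $\ell\ge n_1$ and an integer $m\ge1$. The kernel
\[
\tilde k(a,b)=e^{(b-a)/(m\ell)}k^{(\ell)}(a,b)
\]
is admissible with range $L\wedge\ell$. Its constants are those of $k$, except that $C_K$ becomes $eC_K$. We must bound the corresponding sum $\tilde A$.

For $1\le j\le m$, let $a_j=\sum_{(j-1)\ell<n\le j\ell}Z_n$. By concavity, $\sum_ja_j^s\le m^{1-s}A^s$. So there is a deterministic $j$ with $\EE a_j^s\le m^{-s}\chi$. Put $T=j\ell\le m\ell$.

If a path has jumps at most $\ell$ and ends after $T$, then its last point in $[0,T]$ lies in $(T-\ell,T]$. Applying \eqref{eq:cut} to $\tilde k$, we get
\[
\tilde A_N\le eA+e^2C_K\,a_j\,\theta_T\tilde A_N^* .
\]
The last two random factors are independent. By Lemma \ref{lem:restart},
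\[
\EE\tilde A_N^s\le e\chi+C_3m^{-s}\chi\,\EE\tilde A_N^s ,
\]
where $C_3$ does not depend on $\ell$ or $m$. Choose $m=\lceil(2C_3\chi)^{1/s}\rceil\le C\chi^{2/\gga}$. Then $\EE\tilde A_N^s\le2e\chi$ for all $N$, which proves \eqref{eq:decay}. The same bound holds for $\tilde B$, with the same $m$.

\smallskip
\emph{Proof of \eqref{eq:mom}.} We sort the paths from $0$ to $n$ according to their longest jump. By \eqref{eq:decay}, those with all jumps at most $n_1$ contribute
\[
\EE\big(Z_n^{(n_1)}\big)^s\le C\chi\,e^{-sn/(mn_1)}\le C\chi\,m^{1/\gga}e^{-cJ/m}n^{-s/\gga}.
\]

Now let $\ell=2^in_1$ with $i\ge1$ and $\ell/2<n/J$. Let $Z_n^{[\ell]}$ be the contribution of the paths whose longest jump lies in $(\ell/2,\ell]$. If such a jump goes from $a$ to $b$, then $[a,b]$ contains a multiple $t$ of $\ell/2$. Moreover, $a+(n-b)\ge n-\ell$. Therefore
\[
Z_n^{[\ell]}\le C\ell^{-1/\gga}e^{-n/(m\ell)}\sum_t
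\Big(\sum_{0\le a\le t}e^{a/(m\ell)}Z^{(\ell)}_{0,a}\Big)
\Big(\sum_{t\le b\le n}e^{(n-b)/(m\ell)}Z^{(\ell)}_{b,n}\Big),
\]
where $t$ ranges over the at most $4n/\ell$ multiples of $\ell/2$ in $[0,n]$. For each $t$, the two brackets are independent, and they are bounded by $\tilde A$ and $\theta_n\tilde B$. Writing $x=n/\ell$, we obtain
\[
\EE\big(Z_n^{[\ell]}\big)^s\le C\chi^2\,n^{-s/\gga}\,x^{1+s/\gga}e^{-sx/m}.
\]
The values of $x$ form a dyadic sequence, and all exceed $J/2$. Summing over them gives at most $C\chi^2m^{1+1/\gga}e^{-cJ/m}n^{-s/\gga}$. This proves \eqref{eq:mom}. \qed

\section{Additional disorder and the directed polymer}\label{sec:dp}

Birkner's criterion is obtained by averaging over the environment along the path $Y$. We show that keeping a small part of this randomness moves the critical point.

Let $(\gep_n)_{n\in\Z}$ be i.i.d.\ symmetric signs, independent of $Y$, and let $\xi_n=1+\alpha\gep_n$ with $0<\alpha\le1/2$. From now on, $\zeta_n=(Y_n-Y_{n-1},\gep_n)$. We set $k=k_{\gb_c}$ and
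\[
k^\xi(a,b)=k(a,b)\,\xi_b .
\]
Quantities built from $k^\xi$ carry a superscript $\xi$. Since $\EE Z_n^\xi=\EE Z_n>1$ for some $n$, the kernel $k^\xi$ is admissible.

\begin{proposition}\label{prop:xi}
For every $\alpha\in(0,1/2]$, one has $\gs^\xi>\gga$.
\end{proposition}

\subsection{Proof of Theorem \ref{th:dp}}

Let $\gb=\lambda(2\kappa)-2\lambda(\kappa)$ and $z=e^\gb-1$. The function $\kappa\mapsto\gb$ is continuous.

We use the spine representation of \cite{B04}. Under the size-biased law $W_n\,d\PP$, the variable $W_n$ is distributed as $\tilde W_n$, defined as follows. Sample $Y$. At each site $(i,Y_i)$, replace the weight $e^{\kappa\omega-\lambda(\kappa)}$ by an independent size-biased copy $\hat\eta_i$, whose mean is $e^\gb$. Then $\tilde W_n$ is the partition function in the resulting environment.

The quantity $\EE|\hat\eta_1-e^\gb|$ is positive and continuous in $\kappa$. Fix $\alpha\in(0,1/2]$ such that $z\alpha\le\frac12\EE|\hat\eta_1-e^\gb|$ for all $\kappa$ near $\kappa_B$. Let $\gep_i^0$ be the symmetric sign indicating on which side of its median $\hat\eta_i$ falls, with ties broken at random. Then
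\[
\EE[\hat\eta_i\gep_i^0]=\EE|\hat\eta_i-\text{median}|\ge\tfrac12\EE|\hat\eta_i-e^\gb|\ge z\alpha .
\]
Multiplying $\gep_i^0$ by an independent sign of suitable mean, we obtain a symmetric sign $\gep_i$ with $\EE[\hat\eta_i\gep_i]=z\alpha$. Equivalently, $\EE[\hat\eta_i\mid\gep_i]=1+z\xi_i$. Consequently,
\[
\EE[\tilde W_n\mid Y,(\gep_i)]=\EE^X\Big[\prod_{i=1}^n\big(1+z\xi_i\ind_{\{X_i=Y_i\}}\big)\Big].
\]
The right-hand side is the sum $A_n$ for the kernel $\frac{z}{e^{\gb_c}-1}k^\xi$. By Proposition \ref{prop:xi} and Corollary \ref{cor:open}, it is almost surely bounded in $n$ when $\kappa$ is slightly larger than $\kappa_B$.

For such $\kappa$, the sequence $(\tilde W_n)$ is tight. Since $\EE[W_n\ind_{\{W_n>u\}}]=\PP(\tilde W_n>u)$, the martingale $(W_n)$ is uniformly integrable. Its limit is then positive with positive probability, hence almost surely by the zero-one law. \qed

\subsection{Proof of Proposition \ref{prop:xi}}

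Fix $s\in[\gga/2,\gga)$. The constants below may depend on $\alpha$, but not on $s$. For $t\ge1$, set
\[
\hat Z_t=Z_t^\xi/\xi_t,\qquad\hat A_t=A^\xi_{t-1}+\hat Z_t,\qquad I_t=\sum_{i=1}^t(\hat Z_i/\hat A_i)^2 .
\]
These variables are measurable with respect to $\cF_t^-$, the $\sigma$-field generated by $\cF_{t-1}$ and $Y_t-Y_{t-1}$.

\smallskip
\emph{Step 1: a supermartingale.} Let $A^{[t]}$ be the sum $A^\xi$ with $\xi_n$ replaced by $1$ for all $n>t$. Put
\[
M_t=\EE[(A^{[t]})^s\mid\cF_t],\qquad\hat M_t=\EE[(A^{[t-1]})^s\mid\cF_t^-].
\]
Then $M_0=\EE A^s$, which is finite by Theorem \ref{th:main}, and $\EE[\hat M_t\mid\cF_{t-1}]=M_{t-1}$.

Separating the paths that have a point at $t$ from the others, we write
\[
A^{[t-1]}=Q+D,\qquad A^{[t]}=Q+\xi_tD,\qquad D=\hat Z_t\,\theta_tA ,
\]
where $Q$ and $D$ do not depend on $\xi_t$. By \eqref{eq:cut}, $Q\le A^\xi_{t-1}(1+C_K\theta_tA_\infty^*)$. Lemma \ref{lem:restart} for the kernel $k$ therefore gives
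\begin{equation}\label{eq:Mhat}
\hat M_t\le C\hat A_t^s\,M_0 .
\end{equation}

Let $\pi=D/(Q+D)$. For $|x|\le1$ we have $\frac12[(1+x)^s+(1-x)^s]\le1-\frac12s(1-s)x^2$. Averaging over $\xi_t$, we get
\[
\EE[M_t\mid\cF_t^-]\le\hat M_t-c\,\EE\big[(Q+D)^s\pi^2\mid\cF_t^-\big].
\]
Apply Jensen's inequality under the conditional law tilted by $(Q+D)^s$, and then \eqref{eq:Mhat}:
\[
\frac{\EE[(Q+D)^s\pi^2\mid\cF_t^-]}{\hat M_t}
\ge\Big(\frac{\EE[D^s\mid\cF_t^-]}{\hat M_t}\Big)^{2/s}
=\Big(\frac{\hat Z_t^sM_0}{\hat M_t}\Big)^{2/s}
\ge c\Big(\frac{\hat Z_t}{\hat A_t}\Big)^2 .
\]
It follows that $M_te^{c_1I_t}$ is a supermartingale, for some $c_1>0$ independent of $s$. Since $M_t\ge(Z_t^\xi)^sM_0$, the maximal inequality gives
\begin{equation}\label{eq:super}
\PP\big(\exists t:\ (Z_t^\xi)^se^{c_1I_t}\ge u\big)\le1/u .
\end{equation}

\smallskip
\emph{Step 2: $I_t$ is large when $Z_t^\xi$ is large.} By (K1), $A_t^\xi\le C_4A^\xi_{t-1}$ for some constant $C_4$. Let $\Lambda>C_4$ be a large constant, and let $T_j=\inf\{t:A_t^\xi\ge\Lambda^j\}$ for $j\ge0$. Then $A^\xi_{T_j}\le C_4\Lambda^j$ when $T_j<\infty$.

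Say that $j$ is \emph{bad} if $T_{j+1}<\infty$ and $Z_n^\xi<\Lambda^j$ for all $n\in(T_j,T_{j+1}]$. In that case, these values $Z_n^\xi$ add up to at least $(\Lambda-C_4)\Lambda^j$. By \eqref{eq:sum1} and Markov's inequality,
\[
\PP(j\text{ is bad}\mid\cF_{T_j})\le\frac{C_0}{\Lambda-C_4}.
\]
Whether $j$ is bad is determined at time $T_{j+1}$. So the probability that at least $11J/12$ of the indices $0,\dots,J-1$ are bad is at most
\[
2^J\Big(\frac{C_0}{\Lambda-C_4}\Big)^{11J/12}\le\Lambda^{-5J/6},
\]
once $\Lambda$ is fixed large enough.

If $T_{j+1}<\infty$ and $j$ is not bad, there is $n\in(T_j,T_{j+1}]$ with $\hat Z_n\ge\Lambda^j/2$ and $\hat A_n\le2C_4\Lambda^{j+1}$. This time contributes at least $(4C_4\Lambda)^{-2}$ to $I$.

Now suppose that $Z_t^\xi\ge e^x$, and let $J=\lfloor x/\log\Lambda\rfloor$. Then $T_J\le t$. Outside the event bounded above, $I_t\ge(4C_4\Lambda)^{-2}J/12$. Combining this with \eqref{eq:super}, we obtain
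\[
\PP\big(\sup_tZ_t^\xi\ge e^x\big)\le Ce^{-5x/6}+Ce^{-(s+c_2)x},
\]
where $c_2>0$ does not depend on $s$. Choose $s>\gga-c_2$. By Lemma \ref{lem:sigma}(b), $\gs^\xi\ge\min(5/6,s+c_2)>\gga$, since $\gga\le2/3$. \qed

\subsection{The pinning model with i.i.d.\ charges}\label{sec:iid}

The proof of Theorem \ref{th:main} also covers the usual disordered pinning model \cite{G}, with kernel
\[
k(a,b)=K(b-a)\,e^{\omega_b+h}.
\]
Assume that the $\omega_n$ are i.i.d.\ and bounded, and that $K(n)n^{1+\alpha}$ is bounded away from $0$ and $\infty$ for some $\alpha>0$. Then (K1) and (K2) hold with $\gga=1/(1+\alpha)$. Section \ref{sec:core} and Lemmas \ref{lem:sigma} and \ref{lem:crit} are valid for every $\gga\in(0,1)$. Lemma \ref{lem:rare} holds with the same proof, without the Gaussian factor.

Hence, whenever the quenched critical point $h_c$ is strictly larger than the annealed one, at $h=h_c$ we have
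\[
c\,u^{-1/(1+\alpha)}\le\PP\Big(\sum_{n\ge0}Z_n\ge u\Big)\le C\,u^{-1/(1+\alpha)}\qquad(u\ge1),
\]
and the contacts of the pinned polymer stay within a tight distance of its ends, as in Theorem \ref{th:main}(3). For such disorder, this extends to the critical point the summability and tightness results of \cite{M,AZ}.

\appendix
\section{Some technical estimates}

\subsection{Proof of Lemma \ref{lem:sigma}}

By (K1), $Z_n\le e^{Cn}$. By Jensen's inequality and dominated convergence, $\EE Z_n^s\le1$ for all $n$ and all finite $s\le\gs$.

(a) Restarting at the first time at which $Z_n\ge u$, we get for all $T,j\ge1$ and finite $s\le\gs$,
\[
\PP\big(\max_{n\le T}Z_n\ge u\big)^j\le\PP\big(\max_{n\le jT}Z_n\ge u^j\big)\le(jT+1)\,u^{-sj}.
\]
Take $j$-th roots, then let $j\to\infty$ and $T\to\infty$.

(b) If $r>\gs$, then $\EE Z_{n_0}^r>1$ for some $n_0$, and $\EE Z_{jn_0}^r$ grows exponentially in $j$. If (K3) failed for all $n_1$ and all integers $y\ge1$, we would have $\EE Z_n^r\le e^r(1+Cn)$, a contradiction.

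Conversely, (K3) and part (a) give $\gs\le r$. For $j=\lceil x/y\rceil$, concatenating $j$ independent blocks gives
\[
\PP(Z_{jn_1}\ge e^x)\ge e^{-ryj}\ge e^{-ry}e^{-rx}.\qquad\qed
\]

\subsection{Proof of Lemma \ref{lem:rare}}

Let $G$ be the first $i\ge0$ such that $Z_{in,(i+1)n}\ge e^g$, and let $T=Gn$. Then $T+n$ is a stopping time with mean at most $n/q$.

Given $G$, the displacements of $Y$ over the first $G$ blocks are i.i.d. They are centered, because $Z_n$ is invariant under $Y\mapsto-Y$, and their second moment is at most $n/\PP(G\ge1)$. Hence
\[
\EE\big[T^{-1}|Y_T|^2\,;\,T>0\big]\le1 .
\]
We have $Z_{T+n}\ge e^gZ_T$, and $Z_T\ge z\,p_T(Y_T)$ if $T>0$. By \eqref{eq:gauss} and Jensen's inequality,
\[
\EE\log Z_{T+n}\ge g-\gga^{-1}\log(n/q)-C\ge1 ,
\]
provided that $C_*$ is large enough. Repeat the construction from time $T+n$, and so on. Superadditivity of $\log Z$ and the law of large numbers give $F(\gb)\ge1/\EE[T+n]\ge q/n$. \qed

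\subsection{Proof of Lemma \ref{lem:crit}}

For $n\ge M$, cut each path from $0$ to $n$ at the jump $(a,b)$ with $a<M\le b$. Using (K1) and the subadditivity of $x\mapsto x^s$, and summing over $n\le N$, we get
\[
\sum_{n\le N}\EE Z_n^s\le\sum_{n<M}\EE Z_n^s+\rho\sum_{n\le N}\EE Z_n^s,\qquad
\rho=C_K^s\sum_{0\le a<M\le b}\frac{\EE Z_a^s}{(b-a)^{1+\eta}} .
\]
The sum over $b$ is at most $C\eta^{-1}(M-a)^{-\eta}$. Treating $a\le M/2$ and $a>M/2$ separately gives $\rho\le C_1D\eta^{-2}M^{-\eta}<1$.

Replacing $k$ by $(1+v)k$ multiplies $\rho$ by at most $(1+v)^M$. So for small $v$ we still have $\rho<1$, and then $\EE A^s\le\sum_n\EE Z_n^s<\infty$. \qed

\end{document}
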